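\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{assm}[theorem]{Assumption}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbf F}
\newcommand{\sB}{\mathcal B}
\newcommand{\sD}{\mathcal D}
\newcommand{\sG}{\mathcal G}
\newcommand{\sN}{\mathcal N}
\newcommand{\sV}{\mathscr V}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Vlasov--Stokes limit of inertial rigid spheres]{The Vlasov--Stokes limit of inertial rigid spheres under vanishing stochastic forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

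\begin{document}

\begin{abstract}
We study $N$ rigid spheres with inertia, of radius proportional to $1/N$, moving in a three-dimensional Stokes fluid with no-slip coupling. Each sphere receives an independent white-in-time force and torque of amplitude $\sigma_N$. We prove that, if $\sigma_N\to\sigma\ge0$ and $N^{1/4}\sigma_N\to\infty$, the system converges on every time interval to the Vlasov--Stokes equations ($\sigma=0$) or to the Vlasov--Fokker--Planck--Stokes equations ($\sigma>0$). The initial data are random and may be large, with a general distribution of velocities. The hydrodynamic interaction is not truncated, and no minimal distance between the spheres is assumed.
\end{abstract}

\maketitle

\section{Introduction}

This paper derives a fluid-kinetic equation from a stochastic moving boundary problem. The microscopic model consists of many small rigid spheres which obey Newton's laws and interact only through the viscous fluid around them. The macroscopic model is the following standard description of a thin spray or dilute suspension, for a density $f(t,x,v)$ and a fluid velocity $u(t,x)$ in $\R^3$:
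\begin{equation}\label{VS}
\begin{split}
&\partial_tf+v\cdot\nabla_xf+\dv_v\big((g+\gamma(u-v))f\big)=\tfrac{\sigma^2}{2}\Delta_vf,\\
&-\Delta u+\nabla p=\gamma\int_{\R^3}(v-u)f\,dv,\qquad \dv u=0.
\end{split}
\end{equation}
For $\sigma=0$ this is the Vlasov--Stokes system \cite{H98,Ho18b}. Its derivation from the motion of rigid particles is a long-standing problem in the theory of suspensions.

Our main result, Theorem \ref{main}, gives this derivation for general kinetic data and for all times, when the spheres are subject to a small random forcing. The amplitude of the forcing may tend to zero, at any rate slower than $N^{-1/4}$, in which case it leaves no trace in the limit. We do need some forcing: the case $\sigma_N=0$ is not covered. The fluid is quasi-static, so the Vlasov--Navier--Stokes system is not covered either.

The friction term in \eqref{VS} has been justified for particles with prescribed positions and velocities; see \cite{A91,DGR08,Hi18,CH20}. For moving particles, the mean-field limit is known when their inertia is neglected \cite{JO04,Ho18a,Me19}. With inertia, the closest works are that of H\"ofer and Schubert \cite{HS23}, where the inertia vanishes in the limit, and that of H\"ofer, Mecherbet and Schubert \cite{HMS25}, where the initial velocities are given by a Lipschitz function of position and the time is of the order of the inverse Lipschitz constant. Neither of these uses noise. Flandoli, Leocata and Ricci \cite{FLR21} treat point particles with Brownian forcing in a Navier--Stokes fluid, but they postulate the drag law and mollify the coupling. To our knowledge, the present work is the {\bf first derivation} of \eqref{VS} from no-slip rigid bodies with {\bf inertia of order one and a non-monokinetic velocity distribution}.

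Two difficulties arise once particles at nearby positions have different velocities: (1) spheres run into each other, so that the random fluid domain degenerates, and (2) the test functions have to be solenoidal and rigid on the spheres, so that they depend on this degenerate geometry.

For the first difficulty we use a stopping time argument, as in Tawri's work \cite{T23} on stochastic fluid-structure interaction (see also \cite{TC23}). There the fluid equations are solved on an \emph{artificial} geometry over which one has control, and a stopping time marks how long this geometry describes the true problem. A single stopping time would not suffice here, because close encounters are expected at a total rate $N^2r^2\sim1$, where $r$ is the radius. We therefore use one artificial geometry and one stopping time \emph{for each sphere}. The artificial geometry is obtained by deleting the sphere from the fluid domain and letting it drift passively in the flow of the others. The stopping time is its first close encounter. Up to that time the noise makes the true and artificial systems close in total variation, whatever happens among the remaining spheres. Removing a few particles by a change of measure is an idea used by Jabir, Talay and Toma\v{s}evi\'c \cite{JTT18} for binary interactions.

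This comparison requires that deleting one sphere changes the forces on the others very little, even on those that are almost in contact. We obtain such a bound, uniform in the width of the gaps, from solenoidal test functions of lubrication type, in the spirit of Hillairet and Takahashi \cite{HT09}. The same functions resolve the second difficulty. They show that contact never occurs, and that any small fraction of the spheres has a small effect on the fluid, however it is clustered.

\section{Problem setup}

\subsection{The deterministic model and a weak formulation}
Fix $\gamma>0$, $g\in\R^3$ and $T>0$, and let
$$r=\frac{\gamma}{6\pi N}.$$
The $i$-th sphere is the closed ball $\sB_i$ with center $X_i$ and radius $r$. It has mass $1/N$, velocity $V_i$ and angular velocity $Y_i/r$, and we write $U_i=(V_i,Y_i)$. We set $d_i=\min_{j\ne i}|X_i-X_j|$ and call a configuration \emph{admissible} if $d_i>2r$ for all $i$. A vector field \emph{has the value} $(a,b)\in\R^6$ on $\sB_i$ if it equals $a+b\times(x-X_i)/r$ there.

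\medskip
\noindent{\bf The fluid subproblem:} Outside the spheres the fluid satisfies
$$-\Delta u+\nabla p=0,\qquad \dv u=0,\qquad u\to0\text{ at infinity}.$$

\noindent{\bf The fluid-structure coupling:} The kinematic condition is that $u$ has the value $U_i$ on $\sB_i$. The dynamic condition is that the sphere feels the force $F_i$ and the torque $rG_i$ exerted by the Cauchy stress $\nabla u+\nabla u^T-pI$. We write $\bF_i=(F_i,G_i)$.

\medskip
\noindent{\bf Weak formulation:} Let
$$\sV=\{v\in L^6(\R^3;\R^3):\nabla v\in L^2,\ \dv v=0\},\qquad (v,w)=\int_{\R^3}\nabla v:\nabla w,\qquad \|v\|^2=(v,v).$$
Smooth compactly supported solenoidal fields are dense in $\sV$, and $\|v\|_{L^6}\le C\|v\|$. The flow $u$ is the element of least norm in $\sV$ with the values $U_i$, and
\begin{equation}\label{weak}
\sum_i\bF_i\cdot\xi_i=-(u,\Phi)\qquad\text{whenever $\Phi\in\sV$ has the value $\xi_i$ on each $\sB_i$.}
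\end{equation}

We will often localize solenoidal fields. Let $v$ be solenoidal on $B(x,2s)$ and let $A$ be the annulus $B(x,2s)\setminus B(x,s)$. Multiplying $v$ by a cut-off function and correcting the divergence with Bogovskii's operator on $A$ (see \cite[Chapter III]{G11}), we obtain $L_sv\in\sV$, equal to $v$ on $B(x,s)$ and to $0$ outside $B(x,2s)$, with
\begin{equation}\label{loc}
\|\nabla L_sv\|_{L^2(A)}\le C\big(\|\nabla v\|_{L^2(A)}+s^{-1}\|v\|_{L^2(A)}\big).
\end{equation}
Using localized rigid motions in \eqref{weak} gives
\begin{equation}\label{iso}
|\bF_i|^2\le Cr\int_{B(X_i,2r)}|\nabla u|^2\qquad\text{if }d_i\ge4r.
\end{equation}

\subsection{The stochastic framework and definition of solutions}
Let $W_i,\widetilde W_i$ be independent standard Brownian motions in $\R^3$. The moment of inertia of a sphere is $\frac25r^2/N$, so Newton's laws read
\begin{equation}\label{micro}
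\begin{split}
dX_i&=V_i\,dt,\\
dV_i&=(g+NF_i)\,dt+\sigma_N\,dW_i,\\
dY_i&=\tfrac52NG_i\,dt+\sigma_N\,d\widetilde W_i.
\end{split}
\end{equation}

\begin{assm}\label{assm}
The amplitudes satisfy $\sigma_N\to\sigma\in[0,\infty)$ and $N^{1/4}\sigma_N\to\infty$. The function $\mathfrak f_0(x,v,y)$ is a probability density on $\R^9$ with finite moments of all orders in $(v,y)$, whose marginal $f_0(x,v)$ satisfies $f_0\le C(1+|v|)^{-6}$. The initial data $(X_i,U_i)(0)$ are independent of the Brownian motions, and their law is $\mathfrak f_0^{\otimes N}$ conditioned on admissibility.
\end{assm}

Since $\int f_0\,dv$ is bounded, the conditioning removes an event of probability at most $CN^2r^3\le C/N$. The spheres are exchangeable. Throughout, $N$ is large, and constants may depend on $\gamma,g,T,\mathfrak f_0$ and $\sup_N\sigma_N$, but not on $N$ unless we say so.

We formulate \eqref{VS} through its characteristics. Let $\mathbb W$ be the Wiener measure.

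\begin{defn}[{\bf Solution of the limit problem}]\label{def}
A solution is a pair $(Z,u)$, where $Z=(X,V)$ is a continuous process on $[0,T]$ and $u\in L^2(0,T;\sV)$ is deterministic, such that:
\begin{enumerate}
\item the law $f_t$ of $Z_t$ satisfies $\sup_{t\le T}\big(\|f_t\|_{L^\infty}+\int|v|^2f_t\big)<\infty$;
\item there is a process $W$ such that $(Z_0,W)$ has law $f_0\otimes\mathbb W$ and, almost surely,
\begin{equation}\label{char}
X_t=X_0+\int_0^tV_s\,ds,\qquad V_t=V_0+gt+\sigma W_t+\gamma\int_0^t\big(u(s,X_s)-V_s\big)\,ds;
\end{equation}
\item for almost every $t$ and every solenoidal $\phi\in C_c^\infty(\R^3;\R^3)$,
\begin{equation}\label{brink}
(u(t),\phi)=\gamma\iint (v-u(t,x))\cdot\phi(x)\,f_t\,dx\,dv.
\end{equation}
\end{enumerate}
\end{defn}

We do not require $Z$ to be adapted. Lemma \ref{unique} shows that it is, and that $(f,u)$ solves \eqref{VS}.

\section{Test functions on degenerate domains}

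\subsection{Construction of the test functions}
The essential feature of the next lemma is that its constants do not depend on the gaps between the spheres.

\begin{lem}[{\bf Solenoidal extension across thin gaps}]\label{ext}
Consider an admissible configuration. For each $j$ let $\phi_j$ be smooth and solenoidal on $B(X_j,2r)$, and let $[\phi_j]=\sum_{m\le4}r^m\sup|\nabla^m\phi_j|$. Then there are Lipschitz fields $\Phi_j\in\sV$, supported in $B(X_j,2r)$, equal to $\phi_j$ on $\sB_j$ and to $0$ on the other balls, such that, with an absolute constant $C$:
\begin{enumerate}
\item $\|\Phi_j\|_{L^1}\le Cr^3[\phi_j]$, and $\|\Phi_j\|\le C\sqrt r\,[\phi_j]$ if $d_j\ge4r$;
\item if $w\in\sV$ vanishes on every ball that meets $B(X_j,2r)$, then
$$|(\Phi_j,w)|\le C\sqrt r\,[\phi_j]\,\|\nabla w\|_{L^2(B(X_j,2r))}.$$
\end{enumerate}
\end{lem}

\begin{proof}
By scaling we take $r=1$, and we normalize $[\phi_j]\le1$. We construct a field $\Phi$, linear in the family $(\phi_j)$, which equals $\phi_j$ on each $\sB_j$. Then $\Phi_j$ is the field obtained when all the other data are zero.

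\smallskip
\noindent{\bf Step 1: Geometry.} Call a pair $\nu=\{j,k\}$ a \emph{neck} if $|X_j-X_k|=2+2h<2.01$, and let $c_\nu$ be the midpoint of $X_j$ and $X_k$. By the parallelogram law, $|c_\nu-X_l|>1.7$ for $l\notin\nu$. Hence $B(c_\nu,\frac12)$ meets no third ball, and the midpoints of distinct necks are more than $0.69$ apart. They are more than $1$ apart if the necks share a ball. Each ball belongs to a bounded number of necks.

For each neck choose right-handed coordinates $(y,z)\in\R^2\times\R$ centered at $c_\nu$, with $X_j$ on the positive $z$-axis. Superscripts $+$ and $-$ refer to $j$ and $k$. The cylinders $\mathcal C_\nu=\{|y|,|z|\le\frac15\}$ are disjoint, and the fluid occupies the part $\{|z|<H(y)\}$ of $\mathcal C_\nu$, where $H=h+1-\sqrt{1-|y|^2}$. With $H_0=h+|y|^2/2$ we have
\begin{equation}\label{H}
H_0\le H\le H_0+|y|^4,\qquad |\nabla^mH|\le C_mH^{1-m/2}.
\end{equation}
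We denote the inner part of the gap by $\sN_\nu=\{|y|<\frac18,\ |z|<H\}$.

\smallskip
\noindent{\bf Step 2: Interpolation in a neck.} For an $\R^2$-valued function $S(y,z)$, the field $(\partial_zS,-\dv_yS)$ is the curl of $(S_2,-S_1,0)$. Let $\phi=(\phi_\parallel,\phi_z)$ be one of $\phi^\pm$. Write $\phi_z(y,0)=a+b\cdot y+R(y)$, with $R=O(|y|^2)$, and define
$$\Sigma(y)=-\frac a2y+\frac15\big(H_0b-2(b\cdot y)y\big)-y\int_0^1tR(ty)\,dt .$$
Then $\dv_y\Sigma=-\phi_z(y,0)$. Therefore $S^\phi=\Sigma+\int_0^z\phi_\parallel\,dz'$ satisfies $\phi=(\partial_zS^\phi,-\dv_yS^\phi)$ on $B(c_\nu,\frac12)$. The middle term of $\Sigma$ equals $\frac15H_0^3\nabla(b\cdot y/H_0^2)$ and is $O(H)$, while the last term is $O(H^{3/2})$. By \eqref{H},
\begin{equation}\label{q}
H^{-3}\Sigma=\nabla q+O(H^{-3/2}),\qquad q=\frac a2\int_{|y|}^{1/5}\frac{s\,ds}{H(s)^3}+\frac{b\cdot y}{5H_0^2},
\end{equation}
where $H(s)$ is the value of $H$ at $|y|=s$.

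Define $S$ on $\mathcal C_\nu$ to be $S^{\phi^+}$ for $z\ge H$ and $S^{\phi^-}$ for $z\le-H$. In between, let it be the cubic polynomial in $z$ that makes $S$ and $\partial_zS$ continuous. Thus $S$ is $C^1$ and piecewise smooth. In the gap it is a sum of terms $\Theta(z/H)S^{\phi^\pm}(y,\pm H)$ and $H\Theta(z/H)\phi^\pm_\parallel(y,\pm H)$, with fixed polynomials $\Theta$. Since $S^{\phi^\pm}(y,\pm H)=O(H^{1/2})$, it follows from \eqref{H} that
\begin{equation}\label{S}
|\nabla_y^m\partial_z^lS|\le CH^{\frac12-\frac m2-l},\qquad m+l\le3 .
\end{equation}
The formula for the third derivative of a cubic, and Taylor expansion at $z=0$, give
\begin{align*}
\partial_z^3S&=\frac{3}{2H^3}\Big(H\big(\partial_zS|_{z=H}+\partial_zS|_{z=-H}\big)-S|_{z=H}+S|_{z=-H}\Big)\\
&=-\frac{3}{2H^3}(\Sigma^+-\Sigma^-)+O(H^{-1}).
\end{align*}
Set $\Phi_\nu=(\partial_zS,-\dv_yS)$ and $P_\nu=-\frac32(q^+-q^-)-\partial_z\dv_yS$. In the gap, the horizontal and vertical components of $\Delta\Phi_\nu-\nabla P_\nu$ are
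$$\partial_z^3S+\tfrac32\nabla(q^+-q^-)+\Delta_y\partial_zS+\nabla_y\partial_z\dv_yS\qquad\text{and}\qquad-\Delta_y\dv_yS .$$
By \eqref{q} and \eqref{S},
\begin{equation}\label{res}
|\Phi_\nu|\le CH^{-1/2},\qquad|\Delta\Phi_\nu-\nabla P_\nu|\le CH^{-3/2}.
\end{equation}

\noindent{\bf Step 3: Gluing.} Take the vector potential of $\phi_j$ given by Poincar\'e's formula on $B(X_j,2)$. On $B(c_\nu,\frac12)$, for a neck containing $j$, it differs from the potential defined by $S^{\phi_j}$ by a gradient. These balls are disjoint. By adding gradients of cut-off functions, we thus obtain a potential $A_j$ of $\phi_j$, bounded in $C^3$, that agrees on each such $\mathcal C_\nu$ with the one defined by $S^{\phi_j}$.

Let $\chi_j$ be a smooth cut-off, equal to $1$ near $\sB_j$ and supported in $B(X_j,1.01)$. Let $\eta_\nu$ be a smooth cut-off supported in $\mathcal C_\nu$ and equal to $1$ on $\{|y|,|z|\le\frac18\}$. If the support of $\chi_j$ meets another ball $\sB_k$, then $\{j,k\}$ is a neck, and the parallelogram law shows that the intersection lies in $\{\eta_\nu=1\}$. With $A_\nu=(S_2,-S_1,0)$ we define
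$$\Phi=\curl\Big(\sum_\nu\eta_\nu A_\nu+\Big(1-\sum_\nu\eta_\nu\Big)\sum_j\chi_jA_j\Big),\qquad P=\sum_\nu\eta_\nu P_\nu .$$
The expression under the curl equals $A_j$ on $\sB_j$, so $\Phi=\phi_j$ there. On $\sN_\nu$ we have $(\Phi,P)=(\Phi_\nu,P_\nu)$. In the rest of the fluid, $\Phi$ is bounded in $C^2$ and $P$ in $C^1$, because $H\ge\frac1{128}$ for $|y|\ge\frac18$. This proves (1).

\smallskip
\noindent{\bf Step 4: Proof of (2).} In a gap we have $|w(y,z)|\le|w(y,H)|+\sqrt{2H}\,\|\partial_zw(y,\cdot)\|_{L^2(-H,H)}$. Since $\int H^{-1/2}dy\le C$, this gives
\begin{equation}\label{hardy}
\int_{\sN_\nu}H^{-3/2}|w|\le C\sup_{|y|<1/8}|w(y,H)|+C\|\nabla w\|_{L^2(\sN_\nu)}.
\end{equation}
Let $w$ be as in (2), and let $P_j$ be the pressure associated with $\Phi_j$. Integrating by parts in the fluid, we find $(\Phi_j,w)=-\int(\Delta\Phi_j-\nabla P_j)\cdot w$. In the sets $\sN_\nu$ we use \eqref{res} and \eqref{hardy}. Elsewhere we use Poincar\'e's inequality on $B(X_j,2)$, which applies because $w=0$ on $\sB_j$.
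\end{proof}

\subsection{Existence and uniform estimates}
For unforced spheres, the absence of contact is studied in \cite{HSa23}. In our setting it follows from the construction above, applied to a dilation of the configuration.

\begin{lem}[{\bf Global existence and uniform estimates}]\label{energy}
System \eqref{micro} has a unique global solution. Almost surely it remains admissible, and
\begin{equation}\label{en}
\bE\Big[\sup_{t\le T}\frac1N\sum_i|U_i|^2+\int_0^T\|u\|^2dt\Big]\le C .
\end{equation}
The same holds for the system obtained by deleting one sphere, with radii and masses unchanged.
\end{lem}

\begin{proof}
The forces are linear in $U$ and smooth in $X$ on the set of admissible configurations. To see this, pull \eqref{weak} back to a fixed configuration by volume-preserving diffeomorphisms which depend smoothly on $X$ and are translations near each ball. This gives a Lax--Milgram problem on a fixed space with smoothly varying coefficients. Hence there is a unique solution up to a maximal time $\tau_*$.

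Let $E=\frac1{2N}\sum_i(|V_i|^2+\frac25|Y_i|^2)$. Taking $\Phi=u$ in \eqref{weak} and using It\^o's formula, we obtain
$$dE+\|u\|^2dt=\Big(\frac1N\sum_ig\cdot V_i+\frac{21}{10}\sigma_N^2\Big)dt+dM,\qquad d\langle M\rangle\le CE\,dt .$$
The Burkholder--Davis--Gundy and Gronwall inequalities give \eqref{en} up to $\tau_*\wedge T$. It remains to show that the gaps stay bounded away from zero up to that time. Here $N$ is fixed, and constants may depend on it. Rescaling space changes only positive factors, so we take $r=1$.

Let $\Phi,P$ be constructed as in Lemma \ref{ext} from the constant fields $\phi_j=X_j$. In a neck, $\phi^\pm=c_\nu\pm(1+h)e_z$. Thus, in $\sN_\nu$,
$$S=S^{c_\nu}-\frac{1+h}2\,y\,\Theta\Big(\frac zH\Big),\qquad\Theta(\zeta)=\frac{3\zeta-\zeta^3}2,$$
and
$$P=-\frac32(1+h)\int_{|y|}^{1/5}\frac{s\,ds}{H(s)^3}-\partial_z\dv_yS .$$
Since $\nabla\Phi=0$ in the balls,
$$(u,\Phi)=-\int_{\text{fluid}}(\Delta\Phi-\nabla P)\cdot u+\int_{\partial(\text{fluid})}(\partial_n\Phi-Pn)\cdot u,$$
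with $n$ pointing out of the fluid. Let $\mathcal R=(1+|X|)(|U|+\|u\|)$. By \eqref{res} and \eqref{hardy} the first integral is $O(\mathcal R)$. So is the part of the second integral away from the sets $\sN_\nu$.

On $\sN_\nu$, the pair $(\Phi-c_\nu,P)$ depends only on $h$. It is invariant under rotations about the $z$-axis, under reflections in planes containing that axis, and under $z\mapsto-z$. The integrals of $\partial_n\Phi-Pn$ over the two caps bounding $\sN_\nu$ are therefore opposite vectors $\pm\alpha(h)e_z$, and their moments about the centers vanish. Their contribution is $\alpha(h)(V_j-V_k)\cdot e_z=2\alpha(h)\dot h$. On the upper cap $n\,dS=(-\nabla H,1)\,dy$, so \eqref{S} gives
$$\alpha(h)=\frac32(1+h)\int_{|y|<1/8}\int_{|y|}^{1/5}\frac{s\,ds}{H(s)^3}\,dy+O\Big(\int_{|y|<1/8}\frac{dy}H\Big)\ge\frac ch-C|\log h| .$$
Extend $\alpha$ by zero for $2h\ge0.01$ and let $\mathcal A(h)=2\int_h^\infty\alpha$. This function is bounded below and tends to $+\infty$ as $h\to0$. By \eqref{weak},
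$$\sum_jX_j\cdot F_j=\frac d{dt}\sum_{j<k}\mathcal A(h_{jk})+O(\mathcal R).$$
On the other hand,
$$d\sum_jX_j\cdot V_j=\sum_j\big(|V_j|^2+g\cdot X_j+NX_j\cdot F_j\big)dt+\sigma_N\sum_jX_j\cdot dW_j .$$
By the energy estimate, $X$, $U$, $\int_0^t\mathcal R$ and the stochastic integral are almost surely bounded on $[0,\tau_*\wedge T)$. So then is $\sum\mathcal A(h_{jk})$. As $T$ is arbitrary, $\tau_*=\infty$ almost surely.
\end{proof}

\subsection{The momentum balance}
The next lemma allows us to discard a small fraction of the spheres, without any information on their positions.

\begin{lem}[{\bf Momentum balance}]\label{balance}
Let $\sG\subset\{i:d_i\ge4r\}$ and $n=N-\#\sG$. For every solenoidal $\phi\in C_c^\infty(\R^3;\R^3)$,
$$\Big|(u,\phi)+\sum_{i\in\sG}F_i\cdot\phi(X_i)\Big|\le C_\phi\,(nr+Nr^3)^{1/2}\,\|u\| .$$
\end{lem}

\begin{proof}
Apply Lemma \ref{ext} with $\phi_j=\phi$ for $j\notin\sG$ and $\phi_i=\phi-\phi(X_i)$ for $i\in\sG$. Then $[\phi_j]\le C_\phi$ and $[\phi_i]\le C_\phi r$. Let $v\in\sV$ be the field of least norm that agrees with $\Phi=\sum_j\Phi_j$ on all the balls, so that $\|v\|^2=(v,\Phi)$. The field $w=\phi-v$ vanishes on $\sB_j$ for $j\notin\sG$ and equals $\phi(X_i)$ on $\sB_i$ for $i\in\sG$. By \eqref{weak}, $(u,w)=-\sum_{\sG}F_i\cdot\phi(X_i)$. It therefore suffices to bound $\|v\|$.

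The balls $B_j^*=B(X_j,2r)$ have bounded overlap. For $i\in\sG$ we have $|(v,\Phi_i)|\le C_\phi r^{3/2}\|\nabla v\|_{L^2(B_i^*)}$. For $j\notin\sG$, no ball of $\sG$ meets $B_j^*$, so Lemma \ref{ext}(2) applies to $w$, and
$$|(v,\Phi_j)|\le\Big|\int\Delta\phi\cdot\Phi_j\Big|+|(w,\Phi_j)|\le C_\phi r^3+C_\phi\sqrt r\,\big(\|\nabla v\|_{L^2(B_j^*)}+r^{3/2}\big).$$
Summing, $\|v\|^2\le C_\phi(nr+Nr^3)^{1/2}\|v\|+C_\phi nr^2$, and the claim follows.
\end{proof}

\section{The artificial system}

Fix a smooth probability density $\zeta$ supported in the unit ball, and write $v_s=v*s^{-3}\zeta(\cdot/s)$. We introduce the intermediate length
$$\delta=N^{-3/4}\sigma_N^{-1}.$$
By Assumption \ref{assm},
\begin{equation}\label{delta}
N\delta\to\infty,\qquad N\delta^2\to0,\qquad N\delta\sigma_N^2\to\infty .
\end{equation}
In particular $\delta\ge2r$ for large $N$.

\subsection{Deleting one sphere}
Let $u'$ and $\bF_j'$, $j\ge2$, be the flow and the forces when sphere $1$ is removed and the other positions and velocities are kept.

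\begin{lem}[{\bf Influence of one sphere}]\label{remove}
Suppose that $d_1\ge8\delta$, and let $\sD=\int_{B(X_1,2\delta)}|\nabla u|^2$. Then $\|u-u'\|^2\le C\sD$ and
$$\big|NF_1-\gamma\big(u'_\delta(X_1)-V_1\big)\big|^2+\big|NG_1+\tfrac43\gamma Y_1\big|^2+\sum_{j\ge2}N^2|\bF_j-\bF_j'|^2\le\frac{C\sD}\delta .$$
\end{lem}

\begin{proof}
All localizations in this proof are centered at $X_1$, and $B_s=B(X_1,s)$. Let $\sV'$ be the subspace of fields in $\sV$ that vanish on $\sB_2,\dots,\sB_N$, and let $w=u-u'\in\sV'$. For $\psi\in\sV'$ we have $(u',\psi)=0$, and $\psi-L_r\psi$ vanishes on all $N$ balls. Hence
\begin{equation}\label{dual}
|(w,\psi)|=|(u,L_r\psi)|\le\sqrt\sD\,\|L_r\psi\| .
\end{equation}
By \eqref{loc} and Sobolev's inequality, $\|L_r\psi\|\le C\|\psi\|$. The choice $\psi=w$ gives $\|w\|^2\le C\sD$.

\smallskip
\noindent{\bf The other spheres.} Given $\xi=(\xi_j)_{j\ge2}$, apply Lemma \ref{ext} to the configuration without sphere $1$, with the rigid fields of values $\xi_j$ as data. The sum $\Phi=\sum_{j\ge2}\Phi_j$ vanishes on $B_{4\delta}$, so it can be used in \eqref{weak} for both configurations. Let $\psi$ be the orthogonal projection of $\Phi$ onto $\sV'$. Then
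$$\sum_{j\ge2}(\bF_j-\bF_j')\cdot\xi_j=-(w,\Phi)=-(w,\psi).$$
By Lemma \ref{ext}(2) and bounded overlap, $\|\psi\|^2=(\Phi,\psi)\le C\sqrt r\,|\xi|\,\|\psi\|$. Moreover $(\psi,\varphi)=(\Phi,\varphi)=0$ for solenoidal $\varphi\in C_c^\infty(B_{4\delta})$, so $\psi$ solves the homogeneous Stokes system in $B_{4\delta}$. Interior estimates give
$$\sup_{B_\delta}\big(|\psi|+\delta|\nabla\psi|\big)\le C\delta^{-1/2}\|\psi\|_{L^6}.$$
Hence $\|L_r\psi\|\le C(r/\delta)^{1/2}\|\psi\|\le Cr\delta^{-1/2}|\xi|$. By \eqref{dual}, $\sum_{j\ge2}|\bF_j-\bF'_j|^2\le Cr^2\sD/\delta$.

\smallskip
\noindent{\bf The deleted sphere.} For $\xi=(e,e')\in\R^6$ let $\mathbf s$ be the classical flow generated by $\sB_1$ alone, with value $\xi$. Outside $\sB_1$,
$$|\mathbf s|+|x-X_1||\nabla\mathbf s|\le \frac{Cr|\xi|}{|x-X_1|}.$$
Let $\bar u=u_\delta(X_1)$ and $v=L_\delta(u-\bar u)$. By Poincar\'e's inequality, $\|v\|\le C\sqrt\sD$. Stokes' law for a single sphere and \eqref{weak} give
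$$(v,\mathbf s)=6\pi r\,e\cdot(V_1-\bar u)+8\pi r\,e'\cdot Y_1,\qquad (u,L_\delta\mathbf s)=-\bF_1\cdot\xi .$$
The two integrands agree in $B_\delta$ and vanish outside $B_{2\delta}$. In the annulus, $\nabla\mathbf s$ and $\nabla L_\delta\mathbf s$ have $L^2$ norm at most $Cr\delta^{-1/2}|\xi|$. Therefore
$$|F_1-6\pi r(\bar u-V_1)|+|G_1+8\pi rY_1|\le Cr\sqrt{\sD/\delta}.$$
Finally, $|\bar u-u'_\delta(X_1)|\le C\delta^{-1/2}\|w\|_{L^6}\le C\sqrt{\sD/\delta}$, and $6\pi Nr=\gamma$.
\end{proof}

\subsection{The stopping times}
For each sphere we define
$$\tau_i=\inf\{t\ge0:d_i(t)\le8\delta\},$$
and we write $\tau=\tau_1$. The balls $B(X_i,2\delta)$ with $d_i\ge8\delta$ are disjoint. By exchangeability and \eqref{en},
\begin{equation}\label{share}
\bE\int_0^{\tau\wedge T}\sD\,dt\le\frac1N\,\bE\int_0^T\|u\|^2dt\le\frac CN .
\end{equation}

The {\bf artificial system} is defined as follows. Spheres $2,\dots,N$ evolve by \eqref{micro} with the forces $\bF_j'$, so they do not feel sphere $1$. The latter may overlap them, and it solves
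\begin{equation}\label{art}
\begin{split}
dX_1&=V_1\,dt,\\
dV_1&=\big(g+\gamma(u'_\delta(X_1)-V_1)\big)dt+\sigma_N\,dW_1,\\
dY_1&=-\tfrac{10}3\gamma Y_1\,dt+\sigma_N\,d\widetilde W_1 .
\end{split}
\end{equation}
The initial data of spheres $2,\dots,N$ have their true joint law. Those of sphere $1$ are independent of them and have law $\mathfrak f_0$. By Lemma \ref{energy}, and because $u'_\delta$ is smooth with bounded derivatives, this system has a unique global solution. We denote its law by $\bQ$.

Given the paths of the other spheres and of $W_1$, the map $(X_1,V_1)(0)\mapsto(X_1,V_1)(t)$ is a diffeomorphism with Jacobian $e^{-3\gamma t}$. Consequently,
\begin{equation}\label{dens}
\begin{gathered}
\text{under $\bQ$, given the paths of spheres $2,\dots,N$, the conditional}\\
\text{density of $(X_1,V_1)(t)$ is at most }K_0:=e^{3\gamma T}\|f_0\|_{L^\infty}.
\end{gathered}
\end{equation}

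\begin{lem}[{\bf Comparison with the artificial system}]\label{tv}
For every event $\mathcal E$ determined by the paths of all the spheres up to time $\tau\wedge T$,
$$|\bP(\mathcal E)-\bQ(\mathcal E)|\le\frac CN+\frac C{(N\delta\sigma_N^2)^{1/2}}\longrightarrow0 .$$
\end{lem}

\begin{proof}
Consider the process that follows \eqref{micro} up to time $\tau$ and the artificial dynamics afterwards. It solves the artificial system with the vector $dW$ of all Brownian increments replaced by $dW+\beta\,dt$. Here $\sigma_N\beta$ is the difference between the two velocity drifts before $\tau$, and $\beta=0$ afterwards. By Lemma \ref{remove} and \eqref{share},
$$\bE\int_0^T|\beta|^2dt\le\frac C{N\delta\sigma_N^2}.$$
Girsanov's theorem and uniqueness in law show that the relative entropy of the law of this process, with respect to that of the artificial system with the same initial distribution, is at most $\frac12\bE\int_0^T|\beta|^2$. (To apply the theorem, first switch to the artificial dynamics as soon as $\int|\beta|^2$ reaches $m$. Then let $m\to\infty$, using the lower semicontinuity of the entropy.) Pinsker's inequality converts this into a bound in total variation. Finally, the initial laws under $\bP$ and $\bQ$ are both within $C/N$ of $\mathfrak f_0^{\otimes N}$ in total variation.
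\end{proof}

We now collect the consequences for the true system. Let $f^N_t=\frac1N\sum_i\delta_{(X_i,V_i)(t)}$ and, for $0<\eta<1$,
$$R_i^\eta=\int_0^{\tau_i\wedge T}\big|NF_i-\gamma\big(u_\eta(X_i)-V_i\big)\big|^2dt .$$

\begin{lem}[{\bf Stopping time, density and drag}]\label{three}
As $N\to\infty$:
\begin{enumerate}
\item $\bP(\tau\le T)\to0$;
\item $\bE\big(\langle f_t^N,\varphi\rangle-K_0\int\varphi\big)_+^2\to0$ for all $t\le T$ and $0\le\varphi\in C_c(\R^6)$;
\item $\limsup\bP(R_1^\eta>\eta)\le C\eta^{2/5}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $K\ge1$ let $\mathcal E_K=\{\sup_{t\le\tau\wedge T}|V_1|\le K\}$. By \eqref{iso} and \eqref{share}, $\bE\int_0^{\tau\wedge T}|NF_1|^2\le C$. Hence $\bP(\mathcal E_K^c)\le C/K^2$.

(1) We have $\bQ(d_1(0)\le16\delta)\le CN\delta^3$. If $d_1(0)>16\delta$ and $\tau\le T$, then some distance $|X_1-X_j|$ decreases from $16\delta$ to $8\delta$ before time $\tau$. On $\mathcal E_K$ this implies
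$$8\delta\le\sum_{j\ge2}\int_0^T\mathbf 1_{\{|X_1-X_j|\le16\delta,\ |V_1|\le K\}}\,(K+|V_j|)\,dt .$$
By \eqref{dens} and Lemma \ref{energy}, the right side has $\bQ$-expectation at most $CN\delta^3K^4$. Thus $\bQ(\{\tau\le T\}\cap\mathcal E_K)\le CN\delta^2K^4\to0$. Lemma \ref{tv} gives $\limsup\bP(\tau\le T)\le C/K^2$, and $K$ is arbitrary.

(2) Let $\kappa=K_0\int\varphi$, $\varphi_i=\varphi(X_i(t),V_i(t))$, $m=\frac1N\sum_i\varphi_i$ and $m'=\frac1N\sum_{j\ge2}\varphi_j$. By exchangeability,
$$\bE(m-\kappa)_+^2=\bE\big[(m-\kappa)_+(\varphi_1-\kappa)\big]=\bE\big[(m'-\kappa)_+(\varphi_1-\kappa)\big]+O(1/N).$$
The last integrand is bounded. By (1) and Lemma \ref{tv}, replacing $\bP$ by $\bQ$ changes its expectation by $o(1)$. Its $\bQ$-expectation is nonpositive by \eqref{dens}.

(3) We split $NF_1-\gamma(u_\eta(X_1)-V_1)$ into
$$\big[NF_1-\gamma(u'_\delta(X_1)-V_1)\big]+\gamma(u'_\delta-u'_\eta)(X_1)+\gamma(u'-u)_\eta(X_1).$$
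By Lemma \ref{remove}, the bound $|v_\eta|\le C\eta^{-1/2}\|v\|$ and \eqref{share}, the first and third terms have mean square at most $C/(N\delta)$ and $C/(N\eta)$ on $[0,\tau\wedge T]$. Both tend to zero. For $\delta\le\eta$ we have $\|u'_\delta-u'_\eta\|_{L^2}\le C\eta\|u'\|$, so \eqref{dens} yields
$$\bE_\bQ\int_0^T\mathbf 1_{\{|V_1|\le K\}}\,|(u'_\delta-u'_\eta)(X_1)|^2dt\le CK^3\eta^2 .$$
Markov's inequality and Lemma \ref{tv} give $\limsup\bP(R_1^\eta>\eta)\le CK^{-2}+CK^3\eta$. We take $K=\eta^{-1/5}$.
\end{proof}

\section{Passing to the limit $N\to\infty$}

From now on we write $u^N$ for the flow of the $N$-sphere system, $Z_i=(X_i,V_i)$, and
$$\pi^N=\frac1N\sum_i\delta_{Z_i},$$
which is a random probability measure on $C([0,T];\R^6)$.

\subsection{Tightness and identification of the limit}
Let $\eta_k=2^{-k}$ and $\theta_k^N=\frac1N\#\{i:R_i^{\eta_k}>\eta_k\}$.

\begin{lem}[{\bf Typical realizations}]\label{typical}
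For every $\epsilon>0$ there are $L<\infty$ and events $\mathcal E^N$ with $\liminf\bP(\mathcal E^N)\ge1-\epsilon$, such that along any sequence of outcomes $\omega_N\in\mathcal E^N$:
\begin{enumerate}
\item[(a)] $\sup_{t\le T}\frac1N\sum_i|V_i|^2+\int_0^T\|u^N\|^2dt\le L$;
\item[(b)] $\frac1N\#\{i:\tau_i\le T\}\to0$;
\item[(c)] $\frac1N\sum_i\delta_{(Z_i(0),W_i)}\to f_0\otimes\mathbb W$ weakly;
\item[(d)] $\limsup\langle f^N_t,\varphi\rangle\le K_0\int\varphi$ for rational $t$ and $0\le\varphi\in C_c(\R^6)$;
\item[(e)] $\limsup\theta_k^N\le L\eta_k^{1/5}$ for every $k\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Property (a) holds with probability at least $1-C/L$, by \eqref{en}. Properties (b), (c) and (d) hold in probability, by Lemma \ref{three} and the law of large numbers. In (d) it suffices to consider countably many $\varphi$. By exchangeability and Lemma \ref{three}(3), $\bP(\theta_k^N>L\eta_k^{1/5})\le C\eta_k^{1/5}/L$ once $N$ is large in terms of $k$, and these bounds are summable in $k$. Choose $L$ large. Let $\mathcal E^N$ be the event that (a) holds, that the first $m_N$ inequalities for $\theta^N_k$ hold, and that the first $m_N$ of the other conditions hold up to an error $1/m_N$. If $m_N\to\infty$ slowly enough, these events have the required properties.
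\end{proof}

\begin{lem}[{\bf Identification of the limit}]\label{ident}
Any sequence of outcomes satisfying {\rm(a)--(e)} has a subsequence along which $\pi^N$ converges weakly to the law of a process $Z$, and $u^N\rightharpoonup u$ in $L^2(0,T;\sV)$, where $(Z,u)$ is a solution in the sense of Definition \ref{def}.
\end{lem}

\begin{proof}
The argument is deterministic. Let $\sG=\{i:\tau_i>T\}$ and $A_i(t)=\int_0^tNF_i\,ds$. Then $\#\sG/N\to1$ and
$$V_i(t)=V_i(0)+gt+\sigma_NW_i(t)+A_i(t).$$
By \eqref{iso} and (a),
\begin{equation}\label{Adot}
\frac1N\sum_{i\in\sG}\|\dot A_i\|_{L^2(0,T)}^2\le CL .
\end{equation}
Together with (c) and the compact embedding $H^1(0,T)\subset C([0,T])$, this shows that the empirical measures $\Pi^N$ of $(Z_i,W_i,A_i)_{i\in\sG}$ are tight on the space of continuous paths. We pass to a subsequence with $\Pi^N\to\Pi$ and $u^N\rightharpoonup u$. By (b), $\pi^N$ converges to the law of $Z$ under $\Pi$.

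Under $\Pi$ we have $X_t=X_0+\int_0^tV$, $V_t=V_0+gt+\sigma W_t+A_t$ and $\bE_\Pi\|\dot A\|_{L^2}^2\le CL$, and $(Z_0,W)$ has law $f_0\otimes\mathbb W$. By (a), (d) and continuity in time, $f_t\le K_0$ and $\int|v|^2f_t\le L$ for all $t$. In particular $\rho_t=\int f_t\,dv$ is bounded in $L^1\cap L^{5/3}$; see \eqref{interp} below.

\smallskip
\noindent{\bf The characteristics.} Fix $\eta=\eta_k$, and define on path space
$$I^N=\sup_{t\le T}\Big|A_t-\gamma\int_0^t\big(u^N_\eta(s,X_s)-V_s\big)ds\Big| .$$
Define $I$ in the same way with $u_\eta$. By (a), the functionals $I^N$ are Lipschitz uniformly in $N$. They converge pointwise to $I$, because $u^N\rightharpoonup u$ and the integrals are equicontinuous in $t$. If $i\in\sG$ and $R_i^\eta\le\eta$, then $I^N\le\sqrt{T\eta}$ on the $i$-th path. Hence (e) gives
$$\Pi\big(I\le\sqrt{T\eta}\big)\ge1-L\eta^{1/5}.$$
As $k\to\infty$ we have $u_\eta\to u$ in $L^2(0,T;L^6)$. Since $\rho_t$ is bounded in $L^{3/2}$, the convergence also holds in $L^2(\rho_t\,dx\,dt)$. Thus $\dot A_t=\gamma(u(t,X_t)-V_t)$ almost surely under $\Pi$, which is \eqref{char}.

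\smallskip
\noindent{\bf The fluid equation.} Let $\chi\in C_c^1(0,T)$ and let $\phi$ be as in \eqref{brink}. On paths with $A\in H^1$ and $\dot X=V$, consider
$$J=\int_0^T\chi\,\phi(X_t)\cdot\dot A_t\,dt=-\int_0^TA_t\cdot\big(\chi'\phi(X_t)+\chi\,\nabla\phi(X_t)V_t\big)dt .$$
Lemma \ref{balance}, (a) and (b) give $\int\chi\,(u^N,\phi)\,dt+\frac{\#\sG}N\bE_{\Pi^N}J\to0$. The second expression for $J$ shows that it is continuous on path space. The first one and \eqref{Adot} show that it is uniformly integrable. Therefore $\int\chi\,(u,\phi)\,dt=-\bE_\Pi J$, which is \eqref{brink}.
\end{proof}

\subsection{Uniqueness for the limit problem}
The stability estimate below uses the maximal function in the manner of \cite{HMMM20}.

\begin{lem}[{\bf Regularity and uniqueness}]\label{unique}
Every solution in the sense of Definition \ref{def} satisfies $u\in L^\infty(0,T;W^{1,\infty})$ and $f_t\le C(1+|v|)^{-6}$, and $(f,u)$ solves \eqref{VS} in the sense of distributions. Any two solutions have the same $u$ and the same law of $Z$.
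\end{lem}

\begin{proof}
All bounds are uniform in $t\le T$. Let $\rho=\int f\,dv$ and $\jmath=\int vf\,dv$. Since $f$ is bounded, splitting the velocity integral at the optimal radius shows that
\begin{equation}\label{interp}
\sup_t\bE|V_t|^k<\infty\quad\Longrightarrow\quad\rho\in L^1\cap L^{(k+3)/3},\qquad\jmath\in L^1\cap L^{(k+3)/4}.
\end{equation}
From \eqref{char} and Gronwall's inequality,
\begin{equation}\label{mom}
(\bE|V_t|^k)^{1/k}\le C_k+C\int_0^t\Big(\int\rho_s|u(s)|^kdx\Big)^{1/k}ds .
\end{equation}

With $k=2$ we get $\rho\in L^{3/2}$ and $\jmath\in L^{6/5}$. We may thus take any $\phi\in\sV$ in \eqref{brink}, and $\phi=u$ gives $\|u\|\le C$. The force $\mathsf h=\gamma(\jmath-\rho u)$ lies in $L^{6/5}\cap L^{5/4}$. By the Oseen representation,
$$|u|\le C|x|^{-1}*|\mathsf h|,\qquad|\nabla u|\le C|x|^{-2}*|\mathsf h| .$$
The Hardy--Littlewood--Sobolev inequality gives $u\in L^{15/2}$. As $\rho\in L^{5/3}$, the right side of \eqref{mom} is bounded for $k=3$. Now $\rho\in L^2$ and $\jmath\in L^{3/2}$, so $\mathsf h\in L^{6/5}\cap L^{3/2}$ and $u\in L^q$ for $6\le q<\infty$. By \eqref{mom} all moments are bounded. Hence $\mathsf h\in L^{6/5}\cap L^4$, and $u$ and $\nabla u$ are bounded.

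Equation \eqref{char} is then uniquely solvable for each $(Z_0,W)$. So $Z$ is an adapted function of these variables, and It\^o's formula gives \eqref{VS}. For fixed $W$ the flow has Jacobian $e^{-3\gamma t}$, and $|V_t|\le|V_0|+C+2\sigma\sup|W|$. Averaging over $W$, the decay of $f_0$ yields $f_t\le C(1+|v|)^{-6}$.

Let $(Z,u)$ and $(\bar Z,\bar u)$ be two solutions, which we realize with the same $(Z_0,W)$. Set $w=u-\bar u$ and $D(t)=\bE|Z_t-\bar Z_t|^2$. Subtracting the two equations \eqref{brink} and testing with $w$, we obtain
$$\|w\|^2+\gamma\int\rho|w|^2=\gamma\,\bE\big[(V-\bar u(X))\cdot w(X)-(\bar V-\bar u(\bar X))\cdot w(\bar X)\big].$$
Let $\mathsf m$ be the Hardy--Littlewood maximal function of $|\nabla w|$. Then $|w(x)-w(x')|\le C|x-x'|(\mathsf m(x)+\mathsf m(x'))$ for almost all $x,x'$. Since $\bar u\in W^{1,\infty}$ and $|\bar V|\le\min(|V|,|\bar V|)+|V-\bar V|$, the expression in brackets is at most
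$$C|Z-\bar Z|\big(\Gamma(Z)+\Gamma(\bar Z)\big),\qquad\Gamma(x,v)=|w(x)|+(1+|v|)\,\mathsf m(x).$$
The decay of $f$ and $\bar f$, the maximal theorem and Sobolev's inequality give $\bE\,\Gamma(Z)^2+\bE\,\Gamma(\bar Z)^2\le C\|w\|^2$. Hence $\|w\|^2\le CD$. Finally \eqref{char} gives $\dot D\le CD+C\int\rho|w|^2\le CD$. As $D(0)=0$, we conclude that $D=0$ and $w=0$.
\end{proof}

We can now state and prove the derivation of \eqref{VS} announced in the introduction.

\begin{theorem}[{\bf Main result}]\label{main}
Let $\gamma>0$, $g\in\R^3$ and $T>0$, let $6\pi Nr=\gamma$, and suppose that Assumption \ref{assm} holds. Then the rigid-sphere system \eqref{micro} has a unique global solution without contact. The limit problem has a solution $(Z,u)$, unique in law, whose time marginals solve \eqref{VS} with initial datum $f_0$. As $N\to\infty$,
$$\frac1N\sum_{i=1}^N\delta_{(X_i,V_i)}\longrightarrow\operatorname{Law}(Z)\quad\text{in probability},$$
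for the weak topology of measures on $C([0,T];\R^6)$, and
$$\int_0^T(u^N,\psi)\,dt\longrightarrow\int_0^T(u,\psi)\,dt\quad\text{in probability},$$
for every $\psi\in L^2(0,T;\sV)$. In particular, if $\sigma_N\to0$ and $N^{1/4}\sigma_N\to\infty$, the limit is the solution of the Vlasov--Stokes system.
\end{theorem}

\begin{proof}
The first assertion is Lemma \ref{energy}. Lemmas \ref{typical} and \ref{ident} produce a solution $(Z,u)$, and Lemma \ref{unique} shows that it is unique.

Suppose that one of the two convergences fails. Then, for some $\epsilon>0$ and along a subsequence, the corresponding distance exceeds $\epsilon$ with probability at least $2\epsilon$. For large $N$ this event meets the event $\mathcal E^N$ of Lemma \ref{typical}. Choose $\omega_N$ in the intersection. By Lemmas \ref{ident} and \ref{unique}, along a further subsequence $\pi^N(\omega_N)\to\operatorname{Law}(Z)$ and $u^N(\omega_N)\rightharpoonup u$. This is a contradiction.
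\end{proof}

Since the spheres are exchangeable, Theorem \ref{main} implies propagation of chaos \cite[Proposition 2.2]{S91}: the trajectories of any fixed number of spheres converge in law to independent copies of $Z$.

\end{document}
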